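\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\sym}{{\rm sym}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[The fourth moment of newforms of large level]{On the fourth moment of newforms of large level and the Random Wave Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2010]{Primary: 11F11, 11F70; Secondary: 14G40, 81Q50}

\keywords{Newforms, $L^4$-norm, random wave conjecture, Hodge index theorem, isogeny graphs}

\begin{abstract}
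We prove unconditionally that individual newforms of weight two have the Gaussian fourth moment, provided that they are sufficiently ramified principal series at some auxiliary primes. These primes need only account for a divisor $N^{o(1)}$ of the level $N$. On modular curves the rest of the level is arbitrary. On supersingular isogeny graphs one auxiliary prime suffices.
\end{abstract}

\maketitle

\section{Introduction}

The Random Wave Conjecture (RWC) asserts that the values of a Hecke eigenform become Gaussian as one of its parameters grows. For Maass forms of large eigenvalue, Buttcane and Khan \cite{bk} obtained the predicted fourth moment on the Generalized Lindel\"{o}f Hypothesis (GLH), and Zhu \cite{zhu} has recently obtained it unconditionally. Buttcane and Khan pointed out that holomorphic forms of large weight appear much harder, even on the GLH, because the conductors of the relevant $L$-functions are too large for the size of the family. The same obstacle occurs when the level has a large prime factor. The goal of this paper is to prove the Gaussian asymptotic in the presence of this obstacle. Our main result is unconditional.

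\begin{theorem}\label{main}
There is an absolute constant $m_0$ with the following property. Let $f$ be a newform of weight $2$ for $\Gamma_0(N)$ without complex multiplication. Suppose that there are $r\ge1$ odd primes $p$ such that $p^{m_0}\mid N$ and $f$ is not supercuspidal at $p$. Let $\mu$ be the hyperbolic probability measure on $\Gamma_0(N)\backslash\mathbb{H}$, and scale $f$ so that $\int |yf(z)|^2d\mu=1$. Then
\begin{align}
\int_{\Gamma_0(N)\backslash\mathbb{H}}|yf(z)|^4\,d\mu=2+O\Big(\frac1r+\frac{\log N}{e^{r}}\Big).
\end{align}
\end{theorem}

\noindent The constant $2$ is the fourth moment of a standard complex Gaussian. The error tends to zero as soon as $r-\log\log N\to\infty$. The auxiliary primes may therefore make up a divisor $N^{o(1)}$ of the level, and nothing is assumed about the complementary divisor.

Our second result concerns the discrete form of the RWC. Let $\ell$ be a prime dividing $N$ exactly once. Then $f$ corresponds to a real function $\phi_f$ on the supersingular points of $X_0(N/\ell)$ in characteristic $\ell$. This function is a joint eigenvector of the Brandt matrices, which are the adjacency matrices of the supersingular isogeny graphs. Let $\nu$ be the probability measure giving each point $x$ a mass proportional to $1/|{\rm Aut}(x)|$.

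\begin{theorem}\label{graph}
Let $f$ be a newform of weight $2$ for $\Gamma_0(N)$, and let $\ell\,\|\,N$ be prime. Let $p$ be an odd prime with $p^{2m}\,\|\,N$, $m\ge2$, at which $f$ is not supercuspidal. If $\int\phi_f^2\,d\nu=1$, then
\begin{align}
\int\phi_f^4\,d\nu=3+O\Big(\frac{\log N}{m\log\ell}\Big).
\end{align}
\end{theorem}

\noindent For $N=3^{2m}\ell$ the error is $O(1/m+1/\log\ell)$. So the real Gaussian value is attained whenever $m$ and $\ell$ both tend to infinity, with no relation between them. The condition at $p$ is not a thin one. Among representations of conductor $p^{2m}$, $m\ge 2$, it selects half of the Plancherel measure.

Previous work in the level aspect has given upper bounds. For prime level, Blomer \cite{blo} proved the bound $N^{\epsilon}$ for the fourth moment on average over Maass forms. For individual forms, Liu, Masri and Young \cite{lmy} proved $N^{\frac12+\epsilon}$, and Buttcane and Khan \cite{bk2} proved $N^{\frac14-\delta}$ in large fixed weight. Fischer \cite{fis}, following Ki's work \cite{ki} in the eigenvalue aspect, obtained $N^\epsilon$ when $N$ is a power of a fixed odd prime. At prime level $\ell$, Watson's formula turns the fourth moment into an average of
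\begin{align*}
L(\tfrac12,g)L(\tfrac12,\sym^2f\times g)
\end{align*}
over about $\ell$ forms $g$, and this product has conductor $\ell^5$. The ratio of logarithms is thus $5$, where in \cite{bk} it is $4$. When $N=\ell^{1+o(1)}$ our theorems lie in this longer range. Bounding the $L$-values by the GLH would cost a factor $N^\epsilon$, which is more than a divisor of size $N^{o(1)}$ can recover.

We do not use Watson's formula. The first step is to realize $|f|^2$ as the curvature of a nef adelic line bundle on the modular curve. The curvature of the same bundle at $\ell$ is $\phi_f^2$. The arithmetic Hodge index theorem then bounds the fourth moment, with the loss of at most one logarithm, for every weight two vector in the representation generated by $f$. The second step turns this uniform upper bound into an asymptotic. We show that at a principal series of conductor $p^{2m}$, passing from arbitrary vectors to the newvector contracts the deviation from the Gaussian value by a factor $O(1/m)$. The contraction can be iterated over several primes.

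Several ingredients have antecedents. That heights control equidistribution goes back to Szpiro, Ullmo and Zhang \cite{suz}, and a formulation by energies is in \cite{frl}. The pairing of frequencies in section \ref{diag} is a $p$-adic version of an argument of Zygmund \cite{zyg}, and related arguments appear in \cite{ki,zhu,fis}. The localized pieces of the newvector are variants of Nelson's $p$-adic microlocal lifts \cite{nel}. The use of mixing in section \ref{flow} follows a method of Venkatesh \cite{ven}.

We do not obtain the asymptotic for squarefree level, for weights other than $2$, or for moments beyond the fourth.

\section{Reduction to two propositions}\label{red}

\noindent{\bf Convention.} All implied constants are absolute.

Let $\pi$ be the automorphic representation generated by $f$. For Theorem \ref{main} put $G=\GL_2$. For Theorem \ref{graph} put $G=B^\times$, where $B$ is the quaternion algebra ramified at $\ell$ and $\infty$, and let $\pi^B$ be the Jacquet--Langlands transfer of $\pi$. In the second case $\pi_\ell$ is special, so in both cases $f$ has no complex multiplication.

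Unless otherwise indicated, integrals and norms refer to the invariant probability measure on $[G]=\A^\times G(\Q)\backslash G(\A)$, and $G(\A)$ acts by right translation. The spaces $\pi$ and $\pi^B$ are stable under complex conjugation. Let $\mathcal W$ be the space of real valued forms in $\pi^B$ if $G=B^\times$. If $G=\GL_2$, let it be the space of forms $\xi+\overline\xi$ with $\xi\in\pi$ holomorphic of weight $2$. For nonzero $\phi\in\mathcal W$ define
\begin{align*}
\kappa(\phi)=\|\phi\|_4^4\,\|\phi\|_2^{-4}-3.
\end{align*}
Let $K(n)$ be the principal congruence subgroup of level $n$ in $\GL_2(\widehat\Z)$. For $G=B^\times$ we replace its component at $\ell$ by the maximal compact subgroup of $B_\ell^\times$.

\begin{proposition}\label{upper}
Let $N\mid n$, and let $0\ne\phi\in\mathcal W$ be fixed by $K(n)$. Then $\kappa(\phi)\ll\log n$ if $G=\GL_2$, and $\kappa(\phi)\ll\log n/\log\ell$ if $G=B^\times$.
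\end{proposition}

For a given prime $p$, write $K_s$ for the subgroup of $\GL_2(\Z_p)$ of matrices congruent to the identity modulo $p^s$.

\begin{proposition}\label{contract}
Let $p$ be odd, and let $\pi_p$ be a principal series of conductor $p^{2m}$ with $m\ge2$. Let $0\ne\phi\in\mathcal W$ be fixed by $K_0(p^{2m})\subset\GL_2(\Z_p)$. Suppose that $|\kappa(\phi')|\le A$ for every nonzero, real, $K_m$-invariant $\phi'$ in the span of the $\GL_2(\Q_p)$-translates of $\phi$. Then
\begin{align*}
\kappa(\phi)\ll\frac Am+p^{-m/60}.
\end{align*}
\end{proposition}

We now deduce the theorems. For odd $p$, a special representation with trivial central character has conductor at most $p^2$. Hence $\pi_p$ is a principal series, of even conductor exponent, at each auxiliary prime.

For Theorem \ref{graph}, take $\phi=\phi_f$, the newvector of $\pi^B$. The invariant measure induces $\nu$. By Proposition \ref{upper} with $n=N$ we may take $A\ll\log N/\log\ell$ in Proposition \ref{contract}, and the theorem follows.

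For Theorem \ref{main}, let $p_1<\dots<p_r$ be the auxiliary primes, with $p_k^{2m_k}\,\|\,N$. Let $\mathcal W_k$ consist of the forms in $\mathcal W$ fixed by $K(N)$ and by $K_0(p_i^{2m_i})$ for $i\le k$. Let $A_k$ be the supremum of $|\kappa|$ on $\mathcal W_k\setminus\{0\}$. Proposition \ref{upper} gives $A_0\ll\log N$. If $\phi\in\mathcal W_k$, then the forms $\phi'$ of Proposition \ref{contract} at $p_k$ lie in $\mathcal W_{k-1}$. So if $m_0$ is large enough,
\begin{align*}
A_k\le e^{-1}A_{k-1}+O(1/p_k).
\end{align*}
Since $p_k\ge k$, we get $A_r\ll e^{-r}\log N+1/r$. If $\xi$ is the adelic lift of $f$, then $\xi+\overline\xi\in\mathcal W_r$. Averaging over ${\rm SO}(2)$ shows that
\begin{align*}
\kappa(\xi+\overline\xi)=\frac32\int|yf|^4d\mu-3,
\end{align*}
which proves Theorem \ref{main}.

\section{Preliminaries}

\subsection{Adelic line bundles}\label{adelic}

Let $X$ be a smooth projective connected curve over $\Q$. Its geometric components are conjugate, so a line bundle on $X$ has the same degree on each of them. We use Zhang's integrable adelic line bundles \cite{zha2}. Such a bundle $L$ has a height function $h_L$. At each place $v$ it has a measure $c_1(L)_v$ of total mass $\deg L$ on $X_v$, where $X_v$ is $X(\C)$ or the Berkovich space over $\C_v$. We need three standard facts.

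(i) If $L$ is nef, then $L^2\ge0$ and every $c_1(L)_v$ is nonnegative \cite{zha2}.

(ii) If $s$ is a nonzero rational section of $M$, then by \cite{clt}
\begin{align}\label{induction}
L\cdot M=h_L({\rm div}\,s)-\sum_v\int_{X_v}\log\|s\|_v\,c_1(L)_v.
\end{align}

(iii) (The Hodge index theorem \cite{fal,hri,zha1,yz}.) Let $\deg\mathcal D=0$. Then $\mathcal D$ is a flat bundle with its metrics multiplied by functions $e^{-g_v}$, where $dd^cg_v=c_1(\mathcal D)_v$. The number $-\mathcal D^2$ is the sum of a positive multiple of a N\'eron--Tate height and the energies $\mathcal E_v=-\int g_v\,dd^cg_v\ge0$. In particular
\begin{align}\label{hodge}
\mathcal E_v\le-\mathcal D^2\quad\text{for every }v.
\end{align}
If $c_1(\mathcal D)_\infty$ is smooth and $dA$ is a conformal area element, then
\begin{align}\label{einf}
c_1(\mathcal D)_\infty=\frac1{2\pi}\Delta g_\infty\,dA,\qquad \mathcal E_\infty=\frac1{2\pi}\int|\nabla g_\infty|^2dA.
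\end{align}
Suppose that $X$ has a regular semistable model over $\Z_\ell$, and that $c_1(\mathcal D)_\ell$ is supported on its reduction graph, whose edges have length $1$. Then $g_\ell=g\log\ell$, where $g$ is a function on the graph with $g''(t)dt=c_1(\mathcal D)_\ell$ inside each edge, and
\begin{align}\label{eell}
\mathcal E_\ell=\log\ell\sum_e\int_eg'(t)^2dt.
\end{align}

These statements extend to real linear combinations of finitely many bundles, by linearity and continuity.

\subsection{Line bundles from endomorphisms}

Now let $X=X_K$ be the compactified modular curve over $\Q$ of level $K\subset K(n)$, with $n\ge3$. Let $D$ be the degree of $j:X\to\mathbb P^1$, and $d$ its degree on one geometric component. Let $J={\rm Pic}^0(X)$. Define $\iota:X\to J$ over $\Q$ by sending $x$ to the class of $d\cdot x$ minus the polar divisor of $j$ on the component of $x$.

The principal polarization identifies the Rosati-symmetric elements $T$ of ${\rm End}(J)\otimes\Q$ with ${\rm NS}(J)\otimes\Q$. Let $\mathcal L_T$ be the corresponding symmetric rigidified $\Q$-line bundle with its canonical adelic metric \cite{zha2}. Put
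\begin{align*}
L_T=d^{-2}\iota^*\mathcal L_T,
\end{align*}
and extend linearly to symmetric $T\in{\rm End}(J)\otimes\R$.

\begin{lemma}\label{bundle}
The bundles $L_T$ have the following properties.
\begin{enumerate}
\item[(a)] If $T$ is positive semidefinite, then $L_T^2\ge0$ and every $c_1(L_T)_v$ is nonnegative.
\item[(b)] If $T$ acts on holomorphic differentials as the orthogonal projection onto $\C\omega$, then $c_1(L_T)_\infty$ is the probability measure proportional to $i\,\omega\wedge\overline\omega$.
\item[(c)] The height $h_{L_T}$ vanishes at the cusps. For finite $v$, the measure $c_1(L_T)_v$ vanishes on $\{|j|_v>1\}$.
\item[(d)] Suppose that $X$ has a regular semistable model over $\Z_\ell$, with set of edges $S$. Let $T$ act on the first homology $H_1\subset\R^S$ of the reduction graph through the character group of the toric part of $J$, and by zero on $H_1^\perp$. Then $c_1(L_T)_\ell=\langle Te,e\rangle\,dt$ inside each edge $e$.
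\end{enumerate}
\end{lemma}

\proof
A rational positive definite $T$ gives an ample class, whose canonical metric is nef. A semidefinite $T$ is a limit of these, so (a) follows. The archimedean curvature of $\mathcal L_T$ is the translation invariant form in its class, which gives (b). The first assertion of (c) is the Manin--Drinfeld theorem, by which $\iota$ sends cusps to torsion points.

Let $v$ be a prime. We use the Raynaud uniformization $J_v=E/\Lambda$, where $E$ is an extension of an abelian variety $J'$ of good reduction by a torus. It comes with a map ${\rm trop}:E\to{\rm Hom}(H_1,\R)\cong H_1$. For integral $T$, the pullback of $\mathcal L_T$ to $E$ comes from a bundle on $J'$. Its canonical metric is the model metric of that bundle multiplied by $v^{-Q\circ{\rm trop}}$, where $Q(x)$ is $\frac12\langle Tx,x\rangle$ plus a linear function \cite{gub,djs}.

Let $U\subset X_v$ be an open disc or annulus. Since $U$ is simply connected, $\iota|_U$ lifts to $E$. The resulting map to $J'$ has constant reduction, because an abelian variety contains no rational curve. So over $U$ the bundle $\iota^*\mathcal L_T$ has a generator of norm $v^{-Q\circ{\rm trop}\circ\iota}$.

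On a disc, units have constant absolute value. Thus ${\rm trop}\circ\iota$ is constant and the curvature vanishes. By the theory of the Tate curve, $\{|j|_v>1\}$ is a disjoint union of open discs about the cusps. This proves (c).

On the annulus belonging to an edge $e$, the map ${\rm trop}\circ\iota$ factors through the retraction to $e$. It is affine there, with derivative $d$ times the orthogonal projection of $e$ to $H_1$, since the Abel--Jacobi map tropicalizes to that of the graph \cite{br}. Differentiating $Q$ twice gives (d).
\endproof

\subsection{Reduction at $\ell$}\label{dr}

Let $K=K(n')\cap K_0(\ell)$, with $n'\ge3$ prime to $\ell$. By Deligne and Rapoport \cite{dr}, $X_K$ has a regular semistable model over $\Z_\ell$ to which the morphism $j$ extends. Its geometric special fibre consists of two copies of $X_{K(n')}$ crossing at the set $S$ of supersingular points. The mass formula gives
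\begin{align}\label{mass}
|S|=\frac{\ell-1}{12(\ell+1)}D\le\frac D{12}.
\end{align}
We have $S=B^\times\backslash B^\times(\A_{\rm fin})/K(n')$ with trivial stabilizers, so the invariant measure on $S$ is uniform. The space $H_1$ consists of the functions on $S$ orthogonal to those factoring through the reduced norm. These identifications respect the Hecke operators away from $\ell$ (see \cite[section 3]{rib}).

\subsection{Decay of matrix coefficients}

Let $L^2_0$ be the orthogonal complement of the one-dimensional representations in $L^2([G])$. Write $a(y)=\mat y001\in\GL_2(\Q_p)$.

\begin{lemma}\label{mix}
If $u\in L^2_0$ is fixed by $K_s$, with $s\ge1$, then for every $t\ge 1$
\begin{align*}
\Big\|\sum_{0\le i<t}a(p^i)u\Big\|_2^2\ll st\,\|u\|_2^2.
\end{align*}
\end{lemma}

\proof
By Gelbart and Jacquet \cite{gj}, the irreducible constituents of $L^2_0$ under ${\rm PGL}_2(\Q_p)$ have smooth matrix coefficients in $L^4$. Hence $L^2_0\otimes\overline{L^2_0}$ is tempered. The translates of $u\otimes\overline u$ under ${\rm PGL}_2(\Z_p)$ span a space of dimension at most $p^{3s}$. So the bound of Cowling, Haagerup and Howe \cite{chh} gives
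\begin{align*}
|\langle a(p^i)u,u\rangle|^2\le p^{3s}(1+|i|)p^{-|i|/2}\|u\|_2^4.
\end{align*}
Using the trivial bound for $|i|\le12s$, we get $\sum_{i\in\Z}|\langle a(p^i)u,u\rangle|\ll s\|u\|_2^2$, and the lemma follows.
\endproof

\section{Proof of Proposition \ref{upper}: The cusps}

From now on $\mu$ denotes the hyperbolic probability measure on $X_K(\C)$.

\begin{lemma}\label{cusp}
Let $N\mid n$, and let $\xi\in\pi$ be holomorphic of weight $2$, fixed by $K(n)$, with $\|\xi\|_2=1$. Then
\begin{align*}
\int\log(1+|j|^2)\,|\xi|^2d\mu\ll\log n.
\end{align*}
\end{lemma}

\proof
Write the Eisenstein series of level one as $E(z,s)=\frac{3/\pi}{s-1}+E_0(z)+O(s-1)$. By the Kronecker limit formula, $E_0(z)=y-\frac3\pi\log y+O(1)$ on the standard fundamental domain, where also $\log(1+|j|^2)\ll y$. It therefore suffices to bound $\int E_0|\xi|^2d\mu$ from above by $O(\log n)$.

Let $Z(s)=\int E(\cdot,s)|\xi|^2d\mu$. Its residue at $s=1$ is $3/\pi$, so
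\begin{align}\label{logder}
\int E_0|\xi|^2d\mu=\frac3\pi\,\frac d{ds}\log\big((s-1)Z(s)\big)\Big|_{s=1}.
\end{align}
By Rankin--Selberg unfolding, $Z(s)$ is a positive constant times
\begin{align*}
\frac{\Gamma(s+1)}{(4\pi)^s}\,\frac{\zeta^{(n)}(s)L^{(n)}(s,\sym^2f)}{\zeta^{(n)}(2s)}\,Z_n(s),\qquad Z_n(s)=\iint|W(a(y)k)|^2|y|^{s-1}d^\times y\,dk.
\end{align*}
The superscript removes the Euler factors at the primes $q\mid n$. The function $W$ is the Whittaker function of $\xi$ at these primes taken together, $y$ runs over $\prod_{q\mid n}\Q_q^\times$, and $k$ runs over $\prod_{q\mid n}\GL_2(\Z_q)$. Since $\pi$ is tempered, the integral converges near $s=1$.

As $K(n)$ is normal in $\GL_2(\widehat\Z)$, each translate of $W$ by $k$ is fixed by $K(n)$. Hence $W(a(y)k)=0$ for $|y|>n$. Now $Z_n'(1)/Z_n(1)$ is a mean of $\log|y|$ against a nonnegative measure, so it is at most $\log n$.

The removed Euler factors contribute $O(\sum_{q\mid n}\log q)$ to (\ref{logder}). Finally, since $f$ has no complex multiplication, $L(s,\sym^2f)$ has no zero within distance $c/\log N$ of $s=1$, for an absolute $c>0$ (see \cite{ghl} and \cite[section 5.12]{ik}). With Deligne's bound, this gives in the usual way $\frac{L'}L(1,\sym^2f)\ll\log N$.
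\endproof

\section{Proof of Proposition \ref{upper}: Applying the Hodge index theorem}

If $G=\GL_2$, let $K=K(n)$. If $G=B^\times$, let $K=K(n')\cap K_0(\ell)$, where $n'$ is the part of $15n$ prime to $\ell$. Let $X=X_K$, and let $\mathcal H$ be the rational Hecke algebra of level $K$, taken away from $\ell$ in the second case. It acts on $J$ over $\Q$.

Let $V\subset H^0(X,\Omega^1)\otimes\C$ be the space of holomorphic $K$-invariant forms in $\pi$. By strong multiplicity one, $V$ is a simple $\mathcal H\otimes\C$-module which occurs only once in $H^0(X,\Omega^1)\otimes\C$. In the second case there is an isometric $\mathcal H$-isomorphism $\xi\mapsto\phi_\xi$ from $V$ to the $K(n')$-invariants of $\pi^B$. It suffices to show, for unit vectors $\xi\in V$, that
\begin{align}\label{goal}
\|\xi\|_4^4\ll\log n,\qquad\text{respectively}\qquad\|\phi_\xi\|_4^4\ll\frac{\log n}{\log\ell}.
\end{align}

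Complex conjugation on the second factor of $H^0(X,\Omega^1)\otimes\C$ preserves norms and commutes with $\mathcal H$. It also preserves $V$, because the Hecke eigenvalues of $f$ are real. By the triangle inequality we may assume that it fixes $\xi$. By Wedderburn's theorem, some element of $\mathcal H\otimes\C$ acts on holomorphic differentials as the orthogonal projection onto $\C\xi$. Its conjugate and its adjoint act in the same way. So we may choose it real and self-adjoint, and it then defines a positive semidefinite symmetric $T\in{\rm End}(J)\otimes\R$.

Put $L=L_T$. By Lemma \ref{bundle} we have $L^2\ge0$, $\deg L=1$ and $c_1(L)_\infty=|\xi|^2d\mu$. Let $M=j^*\mathcal O(1)$, with the Fubini--Study metric at infinity and the standard model metrics elsewhere. It is nef of degree $D$. Apply (\ref{induction}) to the section of $M$ vanishing at the cusps. By Lemma \ref{bundle}(c) only the archimedean integral survives, and Lemma \ref{cusp} gives
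\begin{align*}
L\cdot M=\frac12\int\log(1+|j|^2)|\xi|^2d\mu\ll\log n.
\end{align*}
The class $\mathcal D=L-M/D$ has degree zero. Since $L^2\ge0$ and $M^2\ge0$, the inequality (\ref{hodge}) gives
\begin{align}\label{energy}
\mathcal E_v\le\frac{2\,L\cdot M}D\ll\frac{\log n}D\quad\text{for every }v.
\end{align}

\subsection{The archimedean place}

Let $G=\GL_2$ and $\rho=|\xi|^2$. We use the hyperbolic metric, for which $dA=\frac\pi3D\,d\mu$. Away from the zeros of $\xi$ we have $\Delta\log\rho=-2$, so $\rho\Delta\rho=|\nabla\rho|^2-2\rho^2$ everywhere. Integrating by parts gives
\begin{align*}
\int|\nabla\rho|^2d\mu=\int\rho^2d\mu.
\end{align*}
We have $c_1(\mathcal D)_\infty=(\rho-\beta)d\mu$, where $\beta$ is a fixed bounded function on ${\rm SL}_2(\Z)\backslash\mathbb H$. By (\ref{einf}), Green's formula, the Cauchy--Schwarz inequality and (\ref{energy}),
\begin{align*}
\Big(\int\rho(\rho-\beta)d\mu\Big)^2\le\frac{\mathcal E_\infty}{2\pi}\int|\nabla\rho|^2dA\ll\log n\int\rho^2d\mu.
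\end{align*}
Since $\int\rho\beta\,d\mu\ll1$, this proves the first bound in (\ref{goal}).

\subsection{The place $\ell$}

Let $G=B^\times$. By section \ref{dr} and the Jacquet--Langlands correspondence, $T$ acts on $H_1\otimes\C$ as the orthogonal projection onto $\C\phi_\xi$. So by Lemma \ref{bundle}(d), the measure $c_1(L)_\ell$ has constant density
\begin{align*}
b_e=|\phi_\xi(e)|^2/|S|
\end{align*}
on the edge $e$. These densities add up to $1=\deg L$, and the measure is nonnegative, so it has no other mass. The measure $c_1(M)_\ell$ comes from the semistable model and is supported on the vertices.

Thus (\ref{eell}) applies with $g''=b_e$ on $e$. An affine function of slope $b_e$ on a unit interval has mean square at least $b_e^2/12$. Using (\ref{mass}), we get
\begin{align*}
\mathcal E_\ell\ge\frac{\log\ell}{12}\sum_eb_e^2=\frac{\log\ell}{12|S|}\|\phi_\xi\|_4^4\ge\frac{\log\ell}D\|\phi_\xi\|_4^4.
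\end{align*}
With (\ref{energy}) this proves the second bound in (\ref{goal}), and Proposition \ref{upper} follows.

\section{Proof of Proposition \ref{contract}: The diagonal}\label{diag}

\subsection{The newvector}

The representation $\pi_p$ is induced from $(\chi,\chi^{-1})$, where $\chi$ is unitary of conductor $p^m$. Since $p$ is odd and $m\ge2$, the character $\chi^2$ also has conductor $p^m$. We realize $\pi_p$ in $L^2(\Q_p)$, with $g=\mat abcd$ acting by
\begin{align}\label{model}
(gw)(x)=\frac{\chi(\det g)|\det g|^{1/2}}{\chi^2(bx+d)\,|bx+d|}\,w\Big(\frac{ax+c}{bx+d}\Big).
\end{align}
Let $v$ be the unit vector proportional to $\chi^{-1}1_{\Z_p^\times}$. It is fixed by the matrices in $\GL_2(\Z_p)$ with $b\equiv c\equiv0\bmod p^m$. This group is conjugate to $K_0(p^{2m})$, so $v$ is a translate of the newvector.

By uniqueness of the newvector, the translates of $\phi$ span a copy of $\pi_p$. After scaling and translating $\phi$, we therefore have an equivariant isometry $w\mapsto\phi_w$ onto this span, with $\phi_v=\phi$. In particular $|\kappa(\phi)|\le A$, so we may assume that $m\ge30$. Put
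\begin{align*}
j=\lfloor m/2\rfloor,\qquad H=\lfloor m/30\rfloor,\qquad A'=A+p^{-H}.
\end{align*}
(The modular function $j$ will not appear again.)

The span is stable under complex conjugation. Polarizing the hypothesis, we find that any $K_m$-invariant unit vectors $w,w'$ satisfy
\begin{align}\label{wick}
\int|\phi_w|^2|\phi_{w'}|^2=1+|\langle\phi_w,\phi_{w'}\rangle|^2+|\langle\phi_w,\overline{\phi_{w'}}\rangle|^2+O(A).
\end{align}
Since $\pi$ has no nontrivial self-twist, we also have $|\phi_w|^2-1\in L^2_0$ for every unit vector $w$.

\subsection{Pairing of arcs}

An \emph{arc of level $h$}, for $1\le h\le j$, is a coset of $1+p^h\Z_p$ in $\Z_p^\times$. There are $n_h=(p-1)p^{h-1}$ of them. For an arc $I$ write $\phi_I=\phi_{v1_I}$. The vector $v1_I$ is $K_m$-invariant, and $\|\phi_I\|_2^2=1/n_h$.

Let $I$ be the arc of level $j$ containing $x$, and let $t\in p^{m-j}\Z_p$. By (\ref{model}),
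\begin{align}\label{eigen}
\mat1t01\phi_I=\chi^{-1}(1+tx)\phi_I,\qquad\mat10t1\phi_I=\chi^{-1}(1+t/x)\phi_I.
\end{align}
The map $t\mapsto\chi(1+t)$ is an additive character of $p^{m-j}\Z_p$ with kernel $p^m\Z_p$. Hence $\phi=\sum_I\phi_I$ is a decomposition into eigenfunctions with distinct characters. Since $\phi$ is real, it follows that
\begin{align*}
\overline{\phi_I}=\phi_{-I},
\end{align*}
first at level $j$ and then at every level.

Let $I_1,\dots,I_4$ be arcs of level $j$, with $x_i\in I_i$. By (\ref{eigen}), the integral $\int\phi_{I_1}\phi_{I_2}\phi_{I_3}\phi_{I_4}$ vanishes unless $\sum x_i\equiv\sum x_i^{-1}\equiv0\bmod p^j$. Eliminating $x_4$ from the second congruence, we obtain the necessary conditions
\begin{align}\label{cong}
x_1+x_2+x_3+x_4\equiv0,\qquad(x_1+x_2)(x_1+x_3)(x_2+x_3)\equiv0\pmod{p^j}.
\end{align}
As $3H\le j$, one of the three factors is divisible by $p^H$. So a quadruple of arcs of level $H$ contributes to $\int\phi^4$ only if it splits into two pairs of opposite arcs. There are three ways to pair. Any two of them hold together for one arrangement of $(I,I,-I,-I)$, and all three cannot hold together, since $I\ne-I$. By inclusion and exclusion,
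\begin{align*}
\int\phi^4=3\sum_{I,J}\int|\phi_I|^2|\phi_J|^2-3\sum_I\int|\phi_I|^4,
\end{align*}
where the arcs have level $H$. By (\ref{wick}) we have $\int|\phi_I|^4\ll(1+A)n_H^{-2}$. Therefore
\begin{align}\label{paired}
\int\phi^4=3\sum_{J\ne\pm I}\int|\phi_I|^2|\phi_J|^2+O\big((1+A)p^{-H}\big).
\end{align}

Now let $I,J$ be arcs of level $h\le H$ with $J\ne\pm I$. Take $x_1\in I$, $x_2\in-I$, $x_3\in J$ and $x_4\in-J$ in (\ref{cong}). Neither $x_1+x_3$ nor $x_2+x_3$ is divisible by $p^h$, so $x_1+x_2\equiv x_3+x_4\equiv0\bmod p^{j-2h}$. Hence for $h\le k\le j-2h$,
\begin{align}\label{refine}
\int|\phi_I|^2|\phi_J|^2=\sum_{\substack{I'\subset I,\ J'\subset J\\ \text{of level }k}}\int|\phi_{I'}|^2|\phi_{J'}|^2.
\end{align}
In the next section we prove the following.

\begin{lemma}\label{arcs}
If $I,J$ are arcs of level $h\le H$ and $J\ne\pm I$, then
\begin{align*}
\int|\phi_I|^2|\phi_J|^2=n_h^{-2}\big(1+O(A'h/m)\big).
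\end{align*}
\end{lemma}

Assume this for now. Group the pairs in (\ref{paired}) by the least level $h$ at which the arcs containing them are neither equal nor opposite. By (\ref{refine}) with $k=H$, each group is a sum of integrals of the kind in Lemma \ref{arcs}. The number of pairs of level $h$ which occur is $O(n_h^2p^{1-h})$, because for $h\ge2$ the arcs of level $h-1$ containing them are equal or opposite. The main terms add up to $1-2/n_H$. Thus
\begin{align*}
\int\phi^4-3\ll(1+A)p^{-H}+\frac{A'}m\sum_{h\ge1}hp^{1-h}\ll\frac Am+p^{-m/60},
\end{align*}
which is Proposition \ref{contract}.

\section{Proof of Lemma \ref{arcs}}\label{flow}

Put
\begin{align*}
k=j-2h,\qquad\sigma=4h+1,\qquad s=5h+1.
\end{align*}
Since $h\le m/30$ and $m\ge30$, we have $\sigma+2k\ge m$ and $s\le k\le m-s$. Let $w$ be the unit vector $n_k^{1/2}v1_{1+p^k\Z_p}$, and let $u=|\phi_w|^2-1$. For a unit $y$ we have $a(y)\phi_{I'}=\phi_{y^{-1}I'}$. So (\ref{refine}) gives
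\begin{align}\label{mean}
n_h^2\int|\phi_I|^2|\phi_J|^2=1+\mathop{\rm mean}_{y\in I^{-1}J}\langle a(y)u,u\rangle.
\end{align}
Every $y$ here satisfies $y\not\equiv\pm1\bmod p^h$. For a compact subgroup $U$ of ${\rm PGL}_2(\Q_p)$, let $P_U$ denote averaging over $U$. Write $P=P_{K_s}$.

\subsection{Smoothing}

We first show that the mean in (\ref{mean}) is at most $\|Pu\|_2^2$ in absolute value.

Let $t\in p^\sigma\Z_p$. By (\ref{model}), the matrix $\mat1tt1$ preserves the support of $w$ and multiplies $w(x)$ by
\begin{align*}
\chi(1-t^2)\,\chi^{-1}\big((1+t)^2+t(x-1)^2/x\big).
\end{align*}
This is constant on the support, because $\sigma+2k\ge m$. So $u$ is fixed by the group $U_1=\exp(p^\sigma\Z_pY_1)$ in ${\rm PGL}_2(\Q_p)$, and $a(y)u$ is fixed by $U_3=\exp(p^\sigma\Z_pY_3)$, where
\begin{align*}
Y_1=\mat0110,\qquad Y_2=\mat100{-1},\qquad Y_3=\mat0y{1/y}0.
\end{align*}
Let $U_2=\exp(p^\sigma\Z_pY_2)=a(1+p^\sigma\Z_p)$.

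As $y^2-1$ is not divisible by $p^h$, the lattice $\mathfrak l=p^\sigma\sum_i\Z_pY_i$ contains $p^{s-1}\mathfrak{sl}_2(\Z_p)$. Hence
\begin{align*}
[\mathfrak l,\mathfrak l]\subset p^{2\sigma}\mathfrak{sl}_2(\Z_p)\subset p\,\mathfrak l.
\end{align*}
It follows that $U=\exp\mathfrak l$ is a uniform pro-$p$ group, and that multiplication $U_1\times U_2\times U_3\to U$ is a bijection preserving Haar measure \cite[chapters 4 and 9]{ddms}. Thus $P_{U_1}P_{U_2}P_{U_3}=P_U$, and
\begin{align*}
\langle P_{U_2}a(y)u,u\rangle=\langle P_{U_1}P_{U_2}P_{U_3}a(y)u,u\rangle=\langle P_Ua(y)u,P_Uu\rangle.
\end{align*}
The group $U$ contains the image of $K_s$, and $a(y)$ normalizes $K_s$. So the last expression is at most $\|Pu\|_2^2$ in absolute value. Since $I^{-1}J$ is a union of cosets of $1+p^\sigma\Z_p$, the claim follows.

It remains to prove that
\begin{align}\label{last}
\|Pu\|_2^2\ll A's/m.
\end{align}

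\subsection{An irreducible subspace}

Let $\mathcal V$ be the space of functions supported on $p^s\Z_p$ and invariant under translation by $p^{m-s}\Z_p$. By (\ref{model}) it is stable under $K_s$ and fixed pointwise by $K_m$. It has a basis of characteristic functions $\delta_x$ of cosets $x+p^{m-s}\Z_p$, which the lower unipotent matrices in $K_s$ permute transitively.

We claim that $\mathcal V$ is irreducible under $K_s$. Let $x\in p^s\Z_p\setminus p^{m-s}\Z_p$. As $\chi^2$ has conductor $p^m$, there is $b\in p^s\Z_p$ with $\chi^2(1+bx)\ne1$. The matrix $\mat{1+bx}b01\in K_s$ multiplies $\delta_0$ by $\chi(1+bx)$ and $\delta_x$ by $\chi^{-1}(1+bx)$, and these numbers differ. An operator on $\mathcal V$ commuting with $K_s$ must therefore send $\delta_0$ to a multiple of itself. By transitivity it is a scalar, which proves the claim.

By Schur's lemma, $P|\phi_{w'}|^2$ is the same function for every unit vector $w'\in\mathcal V$. Call it $1+u_0$. Then $u_0$ lies in $L^2_0$ and is fixed by $K_s$.

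The matrix $\gamma=\mat1{-1}11\in\GL_2(\Z_p)$ normalizes $K_s$. By (\ref{model}), $\gamma w$ is a multiple of $\chi^{-1}(1-x^2)1_{p^k\Z_p}(x)$. This function lies in $\mathcal V$, because $s\le k\le m-s$. Hence
\begin{align}\label{same}
\|Pu\|_2=\|u_0\|_2.
\end{align}

\subsection{The geodesic flow}

Let $\mathcal V_i$ be the space of functions supported on $p^{s+i}\Z_p$ and invariant under translation by $p^{s+i+H}\Z_p$. It has dimension $p^H$, and $\mathcal V_i=a(p^{-i})\mathcal V_0$. We have $\mathcal V_i\subset\mathcal V$ for $0\le i<t$, where
\begin{align*}
t=m-2s-H+1\ge m/2.
\end{align*}
Let $\mathcal B$ be an orthonormal basis of $\mathcal V_0$, and put
\begin{align*}
u_1=p^{-H}\sum_{w'\in\mathcal B}|\phi_{w'}|^2-1.
\end{align*}
By (\ref{wick}) and Bessel's inequality, $\|u_1\|_2^2\ll A+p^{-H}=A'$.

For $0\le i<t$, the function $1+a(p^{-i})u_1$ is an average of functions $|\phi_{w'}|^2$ over unit vectors $w'\in\mathcal V$. So $Pa(p^{-i})u_1=u_0$. Taking inner products with $u_0$, summing over $i$, and applying Lemma \ref{mix}, we get
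\begin{align*}
t\|u_0\|_2^2=\Big\langle u_1,\sum_{0\le i<t}a(p^i)u_0\Big\rangle\ll(A'st)^{1/2}\|u_0\|_2.
\end{align*}
Thus $\|u_0\|_2^2\ll A's/m$. By (\ref{same}) this is (\ref{last}), and the proof is complete.

\end{document}
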